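\documentclass[12pt]{article}
\begin{document}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\P{\mathbf{P}}
\def\F{\mathcal{F}}
\title{Brody curves in families of curves over abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract} A projective variety is {\em hyperbolic} if every
holomorphic map from $\C$ to it is constant. Lang conjectured that
this holds exactly when all its subvarieties are of general type.
We prove the conjecture for varieties of any dimension that map to an
abelian variety with fibers of dimension at most one. For fibers of
dimension zero the result is due to Green and Kawamata.
\end{abstract}

\noindent
{\bf Introduction}
\vspace{.1in}

Let $X\subset\P^N$ be a complex projective variety, possibly singular.
An entire curve in $X$ is a non-constant holomorphic map $f:\C\to X$.
It is a Brody curve if the Fubini--Study length of $f'$ is bounded.
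By Brody's lemma \cite{Br}, $X$ is hyperbolic in the sense of
Kobayashi if and only if it contains no entire curve, and if and only
if it contains no Brody curve.

Lang \cite{La} conjectured that hyperbolicity is an algebraic
property. More precisely, the following should be equivalent:
\begin{itemize}
\item[(a)] $X$ is hyperbolic;
\item[(b)] every irreducible subvariety of $X$ is of general type;
\item[(c)] every morphism from an abelian variety to $X$ is constant.
\end{itemize}
Each of (a) and (b) evidently implies (c), and a recent preprint of
Qin and Tian \cite{QT} derives (b) from (a). We are concerned with the
other direction, in which an algebraic object has to be produced from
a transcendental curve.

Green \cite{Gr} did this for subvarieties of abelian varieties, and
the work of Kawamata \cite{K1,K2} covers all varieties with a finite
morphism to an abelian variety. There are related results for
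varieties whose fundamental group has a big linear representation
\cite{CDY}, and for surfaces with $c_1^2>c_2$ \cite{McQ}. Here we
allow the morphism to have one-dimensional fibers, with no restriction
on the dimension or the singularities of $X$.
\vspace{.1in}

\noindent
{\bf Theorem.} {\em Suppose that a projective variety $X$ has a
morphism to an abelian variety whose fibers have dimension at most
one. Then {\rm (a)}, {\rm (b)} and {\rm (c)} are equivalent.}
\vspace{.1in}

Demailly \cite{De} showed that his algebraic hyperbolicity follows
from (a) and implies (c). So we obtain
\vspace{.1in}

\noindent
{\bf Corollary.} {\em For these varieties hyperbolicity is equivalent
to algebraic hyperbolicity, and it is preserved by all automorphisms
of the field $\C$.}
\vspace{.1in}

The theorem will be deduced from the following statement.
\vspace{.1in}

\noindent
{\bf Proposition.} {\em Let $\pi:X\to A$ be a morphism from an
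irreducible projective variety to an abelian variety. If
$\dim\pi(X)=\dim X-1$ and all fibers of $\pi$ are hyperbolic, then no
Brody curve is Zariski dense in $X$.}
\vspace{.1in}

We do not prove this for arbitrary entire curves, nor Lang's
conjecture for arbitrary $X$.

The method comes from Eremenko's work \cite{E} on Brody curves
omitting hyperplanes, which refines an argument of Clunie and Hayman
\cite{CH}. He takes the largest disc in which one coordinate of the
curve dominates the others. Strong domination inside forces a steep
slope at a point of contact on the boundary, and a Brody curve cannot
have such a slope. We apply this reasoning to the largest disc in
which {\em two} Brody curves are close, and find that they are close
in the whole plane. The Brody curves with a given direction in $A$
then form a compact analytic space, and the set they sweep out is
algebraic.

For sections of a family over a projective curve, the use of
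hyperbolicity to obtain a compact analytic space goes back to Noguchi
\cite{No}. Our construction of the analytic structure follows the
pattern of Douady \cite{Do}, and deformations of Brody curves in the
uniform norm appear in Gromov's paper \cite{Gro}.

The last section applies the theorem to hypersurfaces in
$A\times\P^2$, where $A$ is simple and $\dim A\geq 2$. We determine
which smooth ample ones are hyperbolic, and in which degrees they
occur.
\vspace{.2in}

\noindent
{\bf Preliminaries}
\vspace{.2in}

We write $B(z,r)$ for the open disc with center $z$ and radius $r$.
Our first lemma plays the part of Lemma 1 in \cite{E}. It says that a
negative function which is strictly subharmonic at scale $R$ falls
steeply from the boundary of a large disc.
\vspace{.1in}

\noindent
{\bf Lemma 1.} {\em Let $R>0$, $\epsilon=1/(2R^2)$ and
$1\leq\ell\leq\rho$. Let $u\leq 0$ be upper semicontinuous in the
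closure of $B(0,\rho+R)$. Suppose that $u(z)\leq h(z)-1$ whenever
$|z|<\rho$ and $h$ is a real affine function with
$$h\geq\max\{ u,-\epsilon\ell^2\}\quad\mbox{in}\quad B(z,R).$$
Then $u\leq-\epsilon\ell$ in $B(0,\rho-1)$.}
\vspace{.1in}

{\em Proof.} Put
$$b(z)=\epsilon\left(\max\{|z|-\rho+\ell,0\}\right)^2-\epsilon\ell^2.$$
In $B(0,\rho-1)$ we have $b\leq-\epsilon(2\ell-1)\leq-\epsilon\ell$,
so it is enough to show that $u\leq b$. Otherwise $u-b$ attains a
positive maximum $t$ at a point $z_1$, and $|z_1|<\rho$ because
$b\geq 0$ elsewhere. The gradient of $b$ is $2\epsilon$-Lipschitz, so
the tangent plane $b_1$ of $b$ at $z_1$ satisfies $b\leq b_1+1/2$ in
$B(z_1,R)$. Thus the hypothesis applies to $h=b_1+t+1/2$. It gives
$u(z_1)\leq u(z_1)-1/2$, which is absurd.
\vspace{.1in}

We shall use three known results.

(K) A normal irreducible projective variety with a finite morphism to
an abelian variety and with a Zariski dense entire curve is itself an
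abelian variety (Kawamata \cite{K1,K2}, see also \cite{NWY}).

(W) In a smooth family of compact curves of genus at least two, equip
the vertical tangent bundle with the Poincar\'e metrics $|\cdot|_P$ of
the fibers. Its curvature form is semi-negative, and it is strictly
negative on every vector whose projection to the base has non-zero
Kodaira--Spencer class (Wolpert \cite{Wo}).

(Y) Let $g(z)=a+zv$ be a Zariski dense line in an abelian variety, and
$D\neq 0$ a reduced effective divisor. Let $m$, $N$ and
$\overline{N}$ be the proximity function, the counting function, and
the counting function without multiplicities of $g$ with respect to
$D$. Then $m(r,D)+N(r,D)=c(D)r^2+O(1)$, and for every $\alpha>0$
\begin{equation}\label{Y}
m(r,D)+N(r,D)-\overline{N}(r,D)\leq\alpha r^2
\end{equation}
outside a set of $r$ of finite measure (Yamanoi \cite{Ya}). Here
$c(D)>0$, because the kernel of the Hermitian form of $D$ is tangent
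to a proper abelian subvariety.
\vspace{.1in}

From now on we suppose that the proposition is false, so that $X$
contains a Zariski dense Brody curve $f_0$. By Liouville's theorem,
$\pi\circ f_0$ is an affine map. We replace $X$ by its normalization,
and $A$ by the middle term of the Stein factorization of $\pi$, which
is an abelian variety by (K). The fibers are still hyperbolic and
$\pi\circ f_0$ is still affine. Now $\pi$ is surjective, its general
fiber is a smooth connected curve of genus at least two, and all lines
in $A$ with direction $v=(\pi\circ f_0)'$ are Zariski dense. We fix an
embedding $X\subset\P^N$.

Let $\F$ be the set of {\em all} holomorphic maps $f:\C\to X$ such
that
$$\pi(f(z))=a_f+zv$$
for some $a_f\in A$. This set is invariant under translations of $z$.
The derivatives of its elements are uniformly bounded, since otherwise
Brody's rescaling would produce an entire curve in a fiber. So $\F$ is
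compact in the topology of locally uniform convergence. Replacing $v$
by a small multiple, we arrange that every $f\in\F$ maps every disc of
radius $4$ into the polydisc $\max|x_i|\leq 2$ of one of the standard
affine charts of $\P^N$.

Choose a reduced divisor $D\neq 0$ in $A$ outside which $\pi$ is
smooth. By the stable reduction theorem \cite{DM}, near a general
point of $D$, where $D=\{ t=0\}$, the family acquires a stable model
after the substitution $t=\tau^e$. The exceptional points lie in a
subvariety of codimension two. After adding to $D$ a further divisor
through this subvariety, we have such a model near every smooth point
of $D$.

If the family is isotrivial, then outside $D$ it is a bundle with
fiber $C$ and finite monodromy. In this case we take for $e$ the order
of the local monodromy, and the stable model is a product with $C$.
The local monodromy is non-trivial around some component $D_1$ of $D$.
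Indeed, otherwise the bundle becomes trivial on a finite unramified
cover of $A$. Then $f_0$ induces a holomorphic map $\C\to C$, which is
constant, and $f_0$ is not Zariski dense.

For $f\in\F$, let $Z(f)$ be the discrete set $(\pi\circ f)^{-1}(D)$.
We call its points simple or multiple according to the intersection
multiplicity. Let $z_0\in Z(f)$ be simple. Near $\pi(f(z_0))$ there
are coordinates $(t,s)$ with $D=\{ t=0\}$ and $v=\partial/\partial t$.
Let $X'$ be the pull-back of the family by $t=\tau^e$. For $a$ near
$a_f$, the line $a+zv$ meets $D$ at a parameter $z(a)$ near $z_0$,
which is holomorphic in $a$. So each $f^*\in\F$ close to $f$ defines a
section
$$\sigma^*(\tau)=f^*(z(a_{f^*})+\tau^e)$$
of $X'$ over a disc $s={\rm const}$. The section defined by $f$ is
denoted by $\sigma$.
\vspace{.1in}

\noindent
{\bf Lemma 2.} {\em There are $r_0>0$ and a function $w$, holomorphic
on $X'$ near $\sigma(\{ 0<|\tau|\leq r_0\})$, with two properties.

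{\rm (i)} For all $f^*\in\F$ close to $f$, the function
$w\circ\sigma^*$ extends holomorphically from the circle $|\tau|=r_0$
to its interior.

{\rm (ii)} Vertical vectors $\xi$ at the points $\sigma(\tau)$,
$0<|\tau|\leq r_0$, satisfy $|\xi|_P\leq{\rm const}\,|dw(\xi)|$.}
\vspace{.1in}

{\em Proof.} The stable model is bimeromorphic to $X'$, so the
$\sigma^*$ extend to holomorphic sections of it. Near a node of the
central fiber this model has an equation $xy=\tau^k$.

We claim that $\sigma^*\to\sigma$ in the stable model, uniformly near
$\tau=0$, when $f^*\to f$. If not, some rescalings
$\sigma_n(\tau_n+\rho_n\zeta)$ converge to a non-constant map $\beta$
from $\C$ to the central fiber. We may assume that
$-\tau_n/\rho_n\to\zeta_0\in\C\cup\{\infty\}$. Suppose that
$\beta(\zeta)$ is a node for some $\zeta\neq\zeta_0$. Near $\zeta$
both $x\circ\beta$ and $y\circ\beta$ are limits of zero-free
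functions, so both vanish identically by Hurwitz's theorem, which is
impossible. Thus $\beta$ maps $\C\backslash\{\zeta_0\}$ into the
complement of the nodes. By stability, all components of this
complement are hyperbolic Riemann surfaces. So $\beta$ is constant,
and the claim follows.

If $\sigma(0)$ is a smooth point of its fiber, let $w$ be a fiber
coordinate there. If it is a node, then $x\circ\sigma^*$ vanishes only
at $\tau=0$, and by Hurwitz's theorem it has the same order $j$ as
$x\circ\sigma$, where $0<j<k$. Then we put $w=x/\tau^j$. In both cases
(i) holds. Moreover, for small $\tau\neq 0$ a disc of fixed radius
about $w(\sigma(\tau))$ in the $w$-plane parametrizes a piece of the
fiber. So (ii) follows from the Schwarz lemma.
\vspace{.1in}

We fix such a $w$ for each $f$ and each simple point. A holomorphic
section $\xi$ of $f^*T\P^N$ over $\C$ will be called {\em admissible}
if it is tangent to the fibers of $\pi$ outside $Z(f)$, and if at each
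simple point $dw(\xi)$ extends holomorphically to $\tau=0$. Nothing
more is required at the multiple points.
\vspace{.1in}

\noindent
{\bf Lemma 3.} {\em An admissible field along $f\in\F$ which is
bounded in the Fubini--Study metric is zero.}
\vspace{.1in}

{\em Proof.} Suppose that $\xi\not\equiv 0$, and put $p=\log|\xi|_P$
and $g=\pi\circ f$. By (W), $p$ is subharmonic outside $Z(f)$. By
Lemma 2 it is bounded above near each simple point, so it is
subharmonic there too.

Let $\theta$ be a section defining $D$, with $|\theta|\leq 1$ in a
smooth metric. \L ojasiewicz's inequality bounds the largest Jacobian
minor of order $N-1$ of the equations of a fiber from below by a
constant times a power of $|\theta|$. So, by the implicit function
theorem, the fiber over $a\notin D$ is, around each of its points, a
graph over a disc of radius at least ${\rm const}\,|\theta(a)|^q$,
with a fixed $q$. The Schwarz lemma gives
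$$p\leq -q\log|\theta\circ g|+O(1).$$
Hence the Riesz charge of $p$ has the form $\mu-\nu$, where
$\mu\geq 0$ and $\nu$ is carried by the multiple points. Its mass at a
point of multiplicity $n\geq 2$ is at most $qn\leq 2q(n-1)$. By
Jensen's formula and (\ref{Y}),
\begin{equation}\label{J}
\int_1^r\frac{\mu(B(0,t))}{t}dt\leq
q\,m(r,D)+2q\left(N(r,D)-\overline{N}(r,D)\right)+O(1)
\leq 3q\alpha r^2
\end{equation}
outside a set of finite measure, for every $\alpha>0$.

Suppose first that the family is not isotrivial. Since $g$ is Zariski
dense, the moduli of the fibers are not constant along it. So the
Kodaira--Spencer class of $v$ is non-zero on a compact neighborhood
$U\subset A\backslash D$ of some point of $g(\C)$. By (W) and the
boundedness of $f'$, we have $\Delta p\geq{\rm const}>0$ in
$g^{-1}(U)$. This set has positive lower density, because $g$ is
almost periodic. For small $\alpha$ this contradicts (\ref{J}).

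Now let the family be isotrivial, and consider a simple point over
$D_1$. In the product model, $\sigma$ is a map to $C$ and $\xi$ is a
holomorphic section of $\sigma^*TC$. Both are equivariant under the
local monodromy $\gamma\neq{\rm id}$. So $\gamma$ fixes $\sigma(0)$,
and $d\gamma$ fixes the value of $\xi$ at $\tau=0$. A non-trivial
automorphism of finite order cannot have derivative $1$ at a fixed
point, so this value is zero. Thus $\mu$ has an atom of mass at least
$1/e$ at every simple point over $D_1$. By (Y), applied to $D_1$ and
to $D$, the counting function of these points is at least
$(c(D_1)-3\alpha)r^2$ outside a set of finite measure. This again
contradicts (\ref{J}), and the lemma is proved.
\vspace{.2in}

\noindent
{\bf Proof of the theorem}
\vspace{.2in}

We first prove the proposition, keeping the notation above. For
$f,f^*\in\F$, let $d(z)$ be the Fubini--Study distance between $f(z)$
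and $f^*(z)$, and let $\delta$ be the distance between $a_f$ and
$a_{f^*}$ in a flat metric on $A$.
\vspace{.1in}

\noindent
{\bf Lemma 4.} {\em There is $R\geq 1$ with the following property.
If $f,f^*\in\F$, $z\in\C$, and $h$ is a real affine function such that
$$d\leq 1/R,\quad d\leq e^h,\quad R\delta\leq e^h
\quad\mbox{in}\quad B(z,R),$$
then $d(z)\leq e^{h(z)-1}$.}
\vspace{.1in}

{\em Proof.} Otherwise there are counterexamples $f_n,f_n^*,h_n$ with
$R=n$ and $z=0$. Along a subsequence, $f_n$ and $f_n^*$ converge to
the same $f\in\F$. Let $c_n$ be entire functions with
$|c_n|=e^{-h_n}$. The functions $c_n(f_n^*-f_n)$, computed in affine
charts, are locally bounded. A subsequence converges to a holomorphic
section $\xi$ of $f^*T\P^N$ with $|\xi|\leq 1$ and $\xi(0)\neq 0$.
Outside $Z(f)$ it is tangent to $X$, and it is vertical because
$|c_n|\delta_n\leq 1/n$.

At a simple point of $Z(f)$, the functions
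$$c_n(z(a_{f_n})+\tau^e)
\left(w(\sigma_n^*(\tau))-w(\sigma_n(\tau))\right)$$
extend holomorphically to $|\tau|<r_0$ by Lemma 2. On $|\tau|=r_0$
they converge uniformly to $dw(\xi)$, since
$z(a_{f_n^*})-z(a_{f_n})=O(\delta_n)$. So $\xi$ is admissible, contrary
to Lemma 3.
\vspace{.1in}

Our first goal is to show that convergence in $\F$ is uniform in the
whole plane:
\begin{equation}\label{main}
\sup_{z\in\C}d(z)\to 0\quad\mbox{as}\quad f^*\to f
\quad\mbox{in}\quad\F.
\end{equation}
Let $R$ be as in Lemma 4, $\epsilon=1/(2R^2)$, and $0<\eta<1/R$. By
compactness of $\F$ and the identity theorem, there is $\eta'>0$ such
that, for all pairs in $\F$ and all $z$,
\begin{equation}\label{prop}
d\leq\eta'\;\mbox{in}\; B(z,1)\quad\mbox{implies}\quad
d<\eta\;\mbox{in}\; B(z,R+3).
\end{equation}
Choose $\ell\geq 2$ with $\eta e^{-\epsilon\ell}\leq\eta'$. If $f^*$
is close enough to $f$, then $d<\eta$ in $B(0,\ell+R)$ and
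$R\delta\leq\eta e^{-\epsilon\ell^2}$. We claim that then $d<\eta$
everywhere.

If not, let $B(0,\rho+R)$ be the largest disc about $0$ in which
$d<\eta$. Then $\rho\geq\ell$, and $d(z_1)=\eta$ at some boundary
point $z_1$. Lemma 4, applied with $h+\log\eta$, shows that
$u=\log(d/\eta)$ satisfies the hypothesis of Lemma 1. Therefore
$d\leq\eta'$ in $B(0,\rho-1)$. This disc contains a unit disc whose
center is at distance $R+2$ from $z_1$. Now (\ref{prop}) gives
$d(z_1)<\eta$. This contradiction proves (\ref{main}).
\vspace{.1in}

Our second goal is to describe $\F$ near each of its points by
analytic equations in $a_f$. A {\em marking} of $f\in\F$ is a choice,
for each $j\in\Z[i]$, of a standard affine chart $\kappa_j$ of $\P^N$
in which $f(B(j,4))$ lies in the polydisc $\max|x_i|\leq 2$. Marked
curves form a compact space, invariant under translations by $\Z[i]$.

Let $H$ be the Banach space of bounded holomorphic maps
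$B(0,2)\to\C^N$, and $E$ the Banach space of bounded families
$y=(y_j)_{j\in\Z[i]}$ of elements of $H$. Fix a marked curve $f$, and
for $f^*$ close to $f$ put
$$y_j(f^*)(z)=\kappa_j(f^*(j+z)).$$
By a {\em relation} we mean a holomorphic function $\Psi$ of $a$ and
finitely many $y_j$, defined near $(a_f,y(f))$, which vanishes at
$(a_{f^*},y(f^*))$ for all $f^*\in\F$ close to $f$. We use three kinds
of relations.
\begin{itemize}
\item For $z\in B(j,2)\cap B(k,2)$, the components of
$y_j(z-j)-\kappa_j\kappa_k^{-1}y_k(z-k)$.
\item For $z\in B(j,2)\backslash Z(f)$, the local equations of the
graph of $\pi$, a manifold at the point in question, evaluated at
$(\kappa_j^{-1}y_j(z-j),a+zv)$.
\item For a simple point $z_0\in B(j,1)$ and $n\geq 0$, the moments
$$\int_{|\tau|=r_0}
w\left(\kappa_j^{-1}y_j(z(a)+\tau^e-j)\right)\tau^n d\tau.$$
Here we take $r_0<1/2$, cut the circle into short arcs, and on each
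arc extend the corresponding branch of $w$ from $X$ to $\P^N$. These
are relations by Lemma 2.
\end{itemize}
Let $L$ be the linear span of the partial differentials $d_y\Psi$ of
these relations at $(a_f,y(f))$. An element of $E$ annihilated by $L$
defines a bounded field along $f$ by the first kind of relations. This
field is vertical by the second kind, and admissible by the third. So
by Lemma 3 the common kernel of $L$ is zero.

Give the closed unit ball of $E$ the topology of locally uniform
convergence of each component. It is compact by Montel's theorem. Call
a bounded linear functional on $E$ {\em weak} if it is continuous on
the ball in this topology. The elements of $L$ are weak, and
\begin{equation}\label{dense}
\mbox{every weak functional is a norm limit of elements of }L.
\end{equation}
Indeed, suppose that a weak $\lambda$ is at distance more than
$\alpha>0$ from $L$. By the Hahn--Banach theorem, the common kernel of
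any finite subset of $L$ contains a point of the unit ball where
$|\lambda|\geq\alpha$. By compactness, so does the common kernel of
$L$, which is impossible.

Cauchy's formula gives
$$y_0(f^*)(z)=\frac{1}{2\pi i}\int_{|\zeta|=3}
\frac{\kappa_0(f^*(\zeta))}{\zeta-z}\,d\zeta,\quad |z|<2.$$
Cut the circle into arcs, each inside some $B(j,1)$, and on such an
arc replace the numerator by $\kappa_0\kappa_j^{-1}y_j(\zeta-j)$. The
integral becomes a holomorphic function $K$ of finitely many $y_j$,
with values in $H$. Expansion of the kernel in powers of $z/\zeta$
shows that $dK$ is a norm limit of finite sums
$\sum\lambda_n(\cdot)\,b_n$, with weak $\lambda_n$ and $b_n\in H$. By
(\ref{dense}) there are finitely many relations $\Psi_n$ such that
$\Theta=K-\sum\Psi_nb_n$ has $\| d_y\Theta\|<1/2$ at $(a_f,y(f))$.
Thus $\Theta$ is bounded in a ball about this point, and
\begin{equation}\label{fix}
\| d_y\Theta\|\leq 1/2,\qquad\Theta(a_{f^*},y(f^*))=y_0(f^*),
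\end{equation}
the inequality in this ball, and the identity for all $f^*\in\F$ close
to $f$.

The same $\Theta$ serves all marked curves in a neighborhood of the
given one, with a ball of half the radius. By compactness, finitely
many functions $\Theta$ serve all marked curves. In particular, the
radius of the ball, the bound for $\Theta$, and the uniform distance
from $f$ within which the identity holds can be chosen independently
of the marked curve.

Apply this to all translates $f(\cdot+j)$, $j\in\Z[i]$. The resulting
functions are the components of a bounded, hence holomorphic, map
$\Phi$ from a neighborhood of $(a_f,y(f))$ in $A\times E$ to $E$. It
satisfies $\| d_y\Phi\|\leq 1/2$ and $\Phi(a_f,y(f))=y(f)$. By the
implicit function theorem, for $a$ in a small ball $V$ about $a_f$ the
equation $\Phi(a,y)=y$ has a unique solution $Y(a)$ near $y(f)$, and
$Y$ is holomorphic. It follows from (\ref{main}) and (\ref{fix}) that
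$$y(f^*)=Y(a_{f^*})$$
for all $f^*\in\F$ close to $f$.

Conversely, $Y(a)$ represents an element $f_a$ of $\F$ lying over the
line $a+zv$ exactly when the maps $\kappa_j^{-1}Y_j(a)(z-j)$ agree on
the overlaps, take values in $X$, and project to this line. Each of
these conditions is analytic in $a$, so together they define an
analytic subset $S\subset V$. We have shown that
$\{ f_a:a\in S\}$ is a neighborhood of $f$ in $\F$, and that $f_a(0)$
is holomorphic in $a$.

In particular, the fibers of the map $\F\to A$, $f\mapsto a_f$, are
discrete. As $\F$ is compact, they are finite, and the part of $\F$
over a small ball in $A$ is a finite union of families $\{ f_a\}$.
Therefore
$$W=\{ f(0):f\in\F\}$$
is a closed analytic subset of $X$ on which $\pi$ has finite fibers.
By Chow's theorem it is algebraic, and $\dim W\leq\dim A<\dim X$. But
$W$ contains $f_0(\C)$, because $\F$ is invariant under translations.
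This contradicts the density of $f_0$ and proves the proposition.
\vspace{.1in}

Now let $\pi:X\to A$ be as in the theorem, and assume (c). Then $X$
contains no rational or elliptic curves, so the fibers of $\pi$ are
hyperbolic. Also, every rational map from a smooth variety to $X$ is a
morphism \cite[Corollary 1.5]{KM}. Hence no subvariety of $X$ of
positive dimension is birational to an abelian variety.

If (a) fails, let $W$ be the Zariski closure of a Brody curve in $X$.
By the proposition, $\dim\pi(W)=\dim W$. Then (K), applied to the
Stein factorization of the normalization of $W$, shows that $W$ is
birational to an abelian variety. So (a) holds.

Property (b) follows from classical results. A variety with a
generically finite map to an abelian variety has Kodaira dimension at
least $0$. By Viehweg's additivity theorem \cite{Vi}, a family of
curves of genus at least two over such a variety has Kodaira dimension
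at least $1$. Every irreducible subvariety of $X$ is birationally of
one of these two kinds. If one of them is not of general type, a very
general fiber of its Iitaka fibration has positive dimension and
Kodaira dimension $0$, so it is of the first kind. By \cite{K2} this
fiber is birational to an abelian variety, which we have excluded.
The theorem is proved.
\vspace{.2in}

\noindent
{\bf Example}
\vspace{.2in}

Let $A$ be a simple abelian variety of dimension $n\geq 2$, and let
$X\subset A\times\P^2$ be a smooth ample divisor of degree $k$ on the
planes $\{ a\}\times\P^2$. By the Lefschetz theorem,
$\pi_1(X)=\pi_1(A)$. So the Albanese map of $X$ is its projection to
$A$, and every local system on $X$ is trivial on the fibers. We claim
that {\em $X$ is hyperbolic if and only if no fiber contains a
rational or elliptic curve}.

Only sufficiency needs a proof. Under this condition the fibers are
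hyperbolic curves, and $k\geq 4$. If $X$ is not hyperbolic, the
theorem gives a non-constant morphism $A'\to X$ from an abelian
variety, which we may take simple. The composition $A'\to A$ is not
constant, so it is an isogeny followed by a translation. The pull-back
of $X$ is a smooth ample divisor in $A'\times\P^2$, and it has a
section over $A'$. This section is a divisor of degree one on the
fibers. But the pull-back has dimension at least three, so by the
Lefschetz theorem its second integral cohomology comes from
$A'\times\P^2$, and all fiber degrees are divisible by $k$. This
proves the claim.

Let $M$ be an ample line bundle on $A$ without base points, and take
for $X$ a general divisor of type $(M,k)$. It is smooth by Bertini's
theorem. Among plane curves of degree $k\geq 4$, the reducible ones
have codimension $k-1$, attained by those containing a line. The
irreducible ones of geometric genus at most one have codimension
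$k(k-3)/2$. If both numbers exceed $n$, the fibers of a general $X$
avoid these curves. Otherwise, either some fiber is the whole plane,
or the fibers form a complete $n$-dimensional family, which meets the
closure of one of these loci. Thus a general $X$ is hyperbolic if and
only if
$$k\geq\max\{ 5,n+2\}.$$

\begin{thebibliography}{99}
\bibitem{Br} R. Brody, Compact manifolds and hyperbolicity,
Trans. Amer. Math. Soc. 235 (1978), 213--219.
\bibitem{CDY} B. Cadorel, Y. Deng and K. Yamanoi, Hyperbolicity and
fundamental groups of complex quasi-projective varieties,
arXiv:2212.12225.
\bibitem{CH} J. Clunie and W. Hayman, The spherical derivative of
integral and meromorphic functions, Comment. Math. Helv. 40 (1966),
117--148.
\bibitem{DM} P. Deligne and D. Mumford, The irreducibility of the
space of curves of given genus, Publ. Math. IHES 36 (1969), 75--109.
\bibitem{De} J.-P. Demailly, Algebraic criteria for Kobayashi
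hyperbolic projective varieties and jet differentials, Proc. Sympos.
Pure Math. 62, Part 2 (1997), 285--360.
\bibitem{Do} A. Douady, Le probl\`eme des modules pour les
sous-espaces analytiques compacts d'un espace analytique donn\'e,
Ann. Inst. Fourier 16 (1966), 1--95.
\bibitem{E} A. Eremenko, Brody curves omitting hyperplanes,
Ann. Acad. Sci. Fenn. Math. 35 (2010), 565--570.
\bibitem{Gr} M. Green, Holomorphic maps to complex tori,
Amer. J. Math. 100 (1978), 615--620.
\bibitem{Gro} M. Gromov, Topological invariants of dynamical systems
and spaces of holomorphic maps I, Math. Phys. Anal. Geom. 2 (1999),
323--415.
\bibitem{K1} Y. Kawamata, On Bloch's conjecture, Invent. Math. 57
(1980), 97--100.
\bibitem{K2} Y. Kawamata, Characterization of abelian varieties,
Compositio Math. 43 (1981), 253--276.
\bibitem{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic
varieties, Cambridge University Press, 1998.
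\bibitem{La} S. Lang, Hyperbolic and Diophantine analysis,
Bull. Amer. Math. Soc. 14 (1986), 159--205.
\bibitem{McQ} M. McQuillan, Diophantine approximations and foliations,
Publ. Math. IHES 87 (1998), 121--174.
\bibitem{No} J. Noguchi, Hyperbolic fibre spaces and Mordell's
conjecture over function fields, Publ. RIMS 21 (1985), 27--46.
\bibitem{NWY} J. Noguchi, J. Winkelmann and K. Yamanoi, Degeneracy of
holomorphic curves into algebraic varieties, J. Math. Pures Appl. 88
(2007), 293--306.
\bibitem{QT} X. Qin and Y. Tian, Hyperbolicity, canonical ampleness,
and compact complex spaces of general type, arXiv:2611.41453.
\bibitem{Vi} E. Viehweg, Canonical divisors and the additivity of the
Kodaira dimension for morphisms of relative dimension one,
Compositio Math. 35 (1977), 197--223.
\bibitem{Wo} S. Wolpert, Chern forms and the Riemann tensor for the
moduli space of curves, Invent. Math. 85 (1986), 119--145.
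\bibitem{Ya} K. Yamanoi, Holomorphic curves in abelian varieties and
intersections with higher codimensional subvarieties, Forum Math. 16
(2004), 749--788.
\end{thebibliography}
\end{document}
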